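\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Lp}{L^2_+}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sfq}{\mathsf{q}}
\newcommand{\ip}[2]{\langle #1\mid #2\rangle}
\DeclareMathOperator{\Dom}{Dom}
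\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Analytic Birkhoff coordinates for (CS)]{Analytic Birkhoff coordinates for the defocusing and focusing Calogero--Sutherland DNLS equation on $\mathbb T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Badreddine showed that the defocusing case $\sigma=1$ of the equation
\[
 i\p_tu+\p_x^2u+2i\sigma u\,\p_x\Pi(|u|^2)=0,\qquad x\in\T,
\]
is linearized by a homeomorphism $\Phi:L^2_+(\T)\to\ell^2(\N_0)$. We prove that $\Phi$ is a real analytic symplectic diffeomorphism at every Sobolev regularity $s\ge0$, the critical one included. We then construct such coordinates for the focusing case $\sigma=-1$, with no restriction on the mass. They cover an open dense set containing the open unit ball. Their range is a union of explicit domains minus a singular set, and a solution blows up exactly when the linear flow reaches that set. It follows that generic focusing solutions of arbitrary mass are global, and that just above mass one there are smooth global solutions whose Sobolev norms exceed any prescribed growth rate along a sequence of times.
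\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Calogero--Sutherland derivative nonlinear Schr\"odinger equation
\begin{equation}\label{CS}\tag{CS}
 i\p_tu+\p_x^2u+2i\sigma u\,\p_x\Pi(|u|^2)=0,\qquad x\in\T=\R/2\pi\mathbb Z,
\end{equation}
in both the defocusing ($\sigma=1$) and the focusing ($\sigma=-1$) case. The unknown lies in the Hardy space $\Lp$ of square integrable functions with nonnegative frequencies, and $\Pi$ is the orthogonal projection onto $\Lp$. The norm $\|\cdot\|$ of $L^2$ is taken with respect to $dx/2\pi$, and $\|u\|^2$ is called the mass.

The space $\Lp$ is critical for scaling. Badreddine \cite{Ba24} proved global well-posedness there for $\sigma=1$, and for $\sigma=-1$ when $\|u\|<1$. Above this threshold smooth focusing solutions can blow up, as shown by Chen and Lenzmann \cite{CL}.

The Lax operator of \eqref{CS} is $L_u=-i\p_x+\sigma u\Pi(\bar u\,\cdot)$. Let $\la_0\le\la_1\le\cdots$ be its eigenvalues, and put
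\begin{equation}\label{eq:mu}
 \mu_0=0,\qquad \mu_n=\la_{n-1}+1\quad(n\ge1),\qquad \gamma_n=\la_n-\mu_n\quad(n\ge0).
\end{equation}
We call $u$ \emph{nonresonant} if
\begin{equation}\label{eq:nonres}
 \la_n\ne\mu_p\qquad\text{whenever }n\ne p,
\end{equation}
and write $\cO$ for the set of such potentials. When $\sigma=1$, $\cO$ is all of $\Lp$. We shall see that for $u\in\cO$ there is a unique orthonormal eigenbasis $(f_n)$ with
\begin{equation}\label{eq:gauge}
 \ip{1}{f_0}>0,\qquad \ip{e^{ix}f_{n-1}}{f_n}>0\quad(n\ge1).
\end{equation}
The \emph{Birkhoff map} is $\Phi(u)=(\zeta_n)_{n\ge0}$, where
\begin{equation}\label{eq:Phi}
 \zeta_n=\frac{\ip{u}{f_n}}{\sqrt{|\kappa_n|}},\qquad
 \kappa_n=\prod_{p\ne n}\frac{\mu_p-\la_n}{\la_p-\la_n}.
\end{equation}
For $\sigma=1$, the normalization \eqref{eq:gauge} and the map \eqref{eq:Phi} were introduced by Badreddine \cite{Ba26}. Her main theorem states that $\Phi:\Lp\to\ell^2$ is a norm-preserving homeomorphism, and she shows that it turns the flow into a rotation.

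\medskip
Let $H^s_+=H^s\cap\Lp$, and let $h^s$ be the space of sequences with $\sum(n+1)^{2s}|\zeta_n|^2<\infty$. Up to a factor $2\pi$, the symplectic form of Killip, Marsden and Vi\c san \cite{KMV} is
\[
 \Omega_u(h_1,h_2)=\im\ip{h_1}{h_2}+2\sigma\ip{\p_x^{-1}\re(\bar uh_1)}{\re(\bar uh_2)},
\]
where $\p_x^{-1}$ has symbol $1/(in)$ for $n\neq0$ and annihilates constants. We first strengthen the theorem of \cite{Ba26} as follows.

\begin{theorem}[Analytic and symplectic Birkhoff map]\label{thm:A}
Let $\sigma=1$. For every $s\ge0$, $\Phi:H^s_+\to h^s$ is a real analytic diffeomorphism. It satisfies $\|\Phi(u)\|_{\ell^2}=\|u\|$ and
\[
 \Omega_u(h_1,h_2)=\im\ip{\dd\Phi(u)h_1}{\dd\Phi(u)h_2}_{\ell^2}.
\]
For $\sigma=-1$ the same holds for $\Phi:\{u\in H^s_+:\|u\|<1\}\to\{\zeta\in h^s:\|\zeta\|_{\ell^2}<1\}$.
\end{theorem}

Next we remove the mass restriction. For $\sigma=-1$ and $k\ge0$, let $\cO_k$ be the set of $u\in\cO$ for which $L_u$ has exactly $k$ eigenvalues below $-1$. Attach to it the signs
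\[
 \eps_n=1\quad\text{if }1\le n\le k,\qquad \eps_n=-1\quad\text{otherwise},
\]
and the open set $\cP_k\subset\ell^2$ defined by $|\zeta_n|^2+|\zeta_{n+1}|^2<1$ for all $n>k$, together with
\[
 \begin{cases}
 |\zeta_0|^2+|\zeta_1|^2<1&\text{if }k=0,\\[2pt]
 k<|\zeta_0|^2-\sum_{n=1}^k|\zeta_n|^2<k+1-|\zeta_{k+1}|^2&\text{if }k\ge1.
 \end{cases}
\]
We identify $\C^{N+1}$ with the sequences supported in $\{0,\dots,N\}$.

\begin{theorem}[Focusing Birkhoff map at arbitrary mass]\label{thm:B}
Let $\sigma=-1$. There are relatively closed sets $\Sigma_k\subset\cP_k$ such that, for every $s\ge0$:
\begin{enumerate}
\item[(i)] The sets $\cO_k\cap H^s_+$ are open in $H^s_+$, and their union is dense.
\item[(ii)] $\Phi:\cO_k\cap H^s_+\to(\cP_k\setminus\Sigma_k)\cap h^s$ is a real analytic diffeomorphism. One has $\gamma_n=\eps_n|\zeta_n|^2$, $\|u\|^2=\sigma\sum\gamma_n$, and
\begin{equation}\label{eq:sympl}
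 \Omega_u(h_1,h_2)=\sum_{n\ge0}\sigma\eps_n\im\bigl(\dd\zeta_n[h_1]\,\overline{\dd\zeta_n[h_2]}\bigr).
\end{equation}
\item[(iii)] For every $N$, the set $\Sigma_k\cap\C^{N+1}$ is semialgebraic of real codimension at least two. In particular $\Sigma_k\cap h^s$ is nowhere dense in $\cP_k\cap h^s$.
\end{enumerate}
\end{theorem}

To treat both signs at once, we agree that $\sigma=1$ means $k=0$, $\cO_0=\Lp$, $\cP_0=\ell^2$, $\Sigma_0=\emptyset$ and $\eps_n\equiv1$. For $\zeta\in\cP_k$ set
\begin{equation}\label{eq:lazeta}
 \la_n(\zeta)=n+\sum_{p\le n}\eps_p|\zeta_p|^2,\qquad
 \omega_n=\sum_{j<n}(2\la_j+1),\qquad
 \Theta_t\zeta=(e^{-i\omega_nt}\zeta_n)_{n\ge0}.
\end{equation}
Given $u_0\in\cO_k$, let $I(u_0)$ be the connected component of $0$ in $\{t:\Theta_t\Phi(u_0)\notin\Sigma_k\}$. Below, $\Phi^{-1}$ denotes the inverse of $\Phi|_{\cO_k}$.

\begin{theorem}[Linearization and blow-up]\label{thm:C}
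Let $\sigma=\pm1$ and $s\ge0$. For $u_0\in\cO_k\cap H^s_+$ define
\begin{equation}\label{eq:flow}
 u(t)=\Phi^{-1}\bigl(\Theta_t\Phi(u_0)\bigr),\qquad t\in I(u_0).
\end{equation}
\begin{enumerate}
\item[(i)] If $u_0$ is smooth, this is the maximal smooth solution of \eqref{CS}. The map $(t,u_0)\mapsto u(t)\in H^s_+$ is continuous, and its domain is open in $\R\times H^s_+$.
\item[(ii)] If $T$ is a finite endpoint of $I(u_0)$, then $u(t)$ converges weakly in $\Lp$ to some $u_*$ as $t\to T$, and $\|u_0\|^2-\|u_*\|^2$ is a positive integer. Moreover $\|u(t)\|_{H^r}\to\infty$ for $0<r\le s$.
\end{enumerate}
\end{theorem}

By (i), formula \eqref{eq:flow} is the unique continuous extension of the smooth flow to this domain. This is what we mean by the solution when $u_0$ is rough.

\begin{corollary}[Almost periodicity in $H^s_+$]\label{cor:ap}
Let $s\ge0$ and $u_0\in H^s_+$, with $\|u_0\|<1$ if $\sigma=-1$. Then the solution is Bohr almost periodic with values in $H^s_+$.
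\end{corollary}

\begin{corollary}[Generic global existence]\label{cor:generic}
Let $\sigma=-1$ and $s\ge0$. The nonresonant data whose solution exists for all $t\in\R$ form a dense $G_\delta$ subset of $H^s_+$.
\end{corollary}

In contrast with Corollary~\ref{cor:ap}, global solutions above mass one obey no universal growth bound.

\begin{theorem}[Arbitrarily fast growth]\label{thm:growth}
Let $\sigma=-1$ and $\rho>0$. There is a nonempty $8$-dimensional real analytic manifold $\mathcal M\subset\cO_1$ of smooth rational functions, with masses in $(1,1+\rho)$, such that:
\begin{enumerate}
\item[(i)] Data that blow up in finite positive time are dense in $\mathcal M$.
\item[(ii)] For each continuous $\chi:[0,\infty)\to(0,\infty)$, there is a dense $G_\delta$ set of $u_0\in\mathcal M$ whose solution is global and satisfies, for all $s>0$,
\[
 \limsup_{t\to+\infty}\frac{\|u(t)\|_{H^s}}{\chi(t)}=\infty,\qquad
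 \liminf_{t\to+\infty}\|u(t)-u_0\|_{H^s}=0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
The radius $1$ in Theorem~\ref{thm:A} cannot be increased, since the constant $u=1$ is resonant when $\sigma=-1$. We do not construct coordinates at resonant potentials, which form a closed nowhere dense set.
\end{remark}

\smallskip
\noindent\textbf{Strategy of the proof.}
With $S$ the multiplication by $e^{ix}$, the Lax operator satisfies
\[
 L_u-\sigma\ip{\cdot}{u}u=S(L_u+1)S^*.
\]
We solve this relation abstractly, replacing $S$ by any isometry with one-dimensional cokernel. The nonresonant solutions are classified exactly by the domains $\cP_k$ (Proposition~\ref{prop:class}). Such a solution comes from a potential if and only if the isometry has no unitary part, and the dimension of that part equals the missing mass (Proposition~\ref{prop:wold}). This defines $\Sigma_k$ and gives bijectivity without any approximation by finite-gap potentials.

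Analyticity at $s=0$ requires a complex neighborhood on which all the coordinates are controlled together. We obtain it from a square function estimate for the resolvent (Lemma~\ref{lem:res}). Combined with the relation above, this estimate shows that each spectral projector differs from the shift of the previous one by a summable error. The differential of $\Phi$ is then Fredholm of index zero, and the inversion formula makes it injective. The symplectic identity and the codimension of $\Sigma_k$ reduce to finite-dimensional computations with Blaschke products.

\smallskip
\noindent\textbf{Related work and remarks.}
The closest work is \cite{Ba26}, which treats $\sigma=1$ and $s=0$ at the topological level. Besides the definition of $\Phi$ and the frequencies $\omega_n$, we borrow from it the reconstruction of the shift in the eigenbasis and the use of Wold's decomposition. That construction descends from the work of G\'erard and Kappeler \cite{GK} on the Benjamin--Ono equation. For that equation analyticity was proved, at subcritical regularity, by G\'erard, Kappeler and Topalov \cite{GKT}; we follow them in normalizing complex eigenfunctions recursively through Riesz projectors. Inverting the differential by the Fredholm alternative is a classical step \cite{KP}. In \cite{KMV}, the form $\Omega$ is shown to be nondegenerate on the domains of Theorem~\ref{thm:A}, and the conserved quantities are shown to commute there. Our results supply Darboux coordinates for it.

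The link between loss of mass and Wold's decomposition is the stability principle of G\'erard and Lenzmann \cite{GL26}. Chen and Lenzmann \cite{CL} use it to characterize the lifespan of smooth focusing solutions. For finite-gap data they prove that the lost mass is an integer, and they also determine blow-up profiles and rates, which we do not address. The identity $|\ip{X}{x}|=1$ in Proposition~\ref{prop:wold} is theirs in the finite-gap case, and Theorem~\ref{thm:C}(ii) carries their mass quantization over to all nonresonant $L^2$ data. They also show that their explicit blow-up solutions are unstable, and announce that there is no blow-up at mass one for $s>3/2$. We are not aware of earlier results giving focusing Birkhoff coordinates, generic global existence at large mass, or unbounded global orbits for \eqref{CS} on $\T$. On the line, multisolitons with polynomially growing Sobolev norms were found in \cite{GL24}. The Baire argument that ends the proof of Theorem~\ref{thm:growth} is modeled on that of G\'erard and Grellier \cite{GG} for the cubic Szeg\H o equation.

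\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{S:2} sets up the Lax operator and its abstract models, whose spectra are described in Section~\ref{S:3}. Section~\ref{S:4} solves the inverse problem, and Section~\ref{S:5} proves analyticity. Section~\ref{S:6} deals with finite-gap data and completes the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}. The dynamical statements are proved in Section~\ref{S:7}.

\section{Notation and preliminaries}\label{S:2}

Inner products are linear in the first argument, and $fg^*$ denotes the operator $\ip{\cdot}{g}f$. We write $z=e^{ix}$, $D=-i\p_x$, $Sf=zf$ and $T_bf=\Pi(bf)$. The norm of $H^s_+$ is the $h^s$ norm of the Fourier coefficients.

We use two standard facts on holomorphic maps of Banach spaces. A uniformly bounded family of such maps on a ball is uniformly Lipschitz on a smaller ball. A locally bounded map into $\ell^\infty$, $h^s$ or $\mathcal B(H^s_+,h^s)$ is holomorphic as soon as its coordinates are.

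\subsection{The Lax operator}
For $u,\bar v\in\Lp$ let $L_{u,v}=D+\sigma T_uT_v$, with domain $H^1_+$. Thus $L_u=L_{u,\bar u}$. The case $j=0$ of the next lemma is known; see \cite[\S3]{KMV}.

\begin{lemma}[Relative compactness]\label{lem:rel}
If $j\in\N_0$, $u\in H^j_+$ and $\bar v\in\Lp$, then $T_uT_v:H^{j+1}_+\to H^j_+$ is compact, with norm at most $2\|u\|_{H^j}\|v\|$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz and Hardy inequalities,
\[
 \sum_{n\ge0}(n+1)^j|\widehat{T_vf}(n)|\le\sum_{m\ge0}(m+1)^j|\hat f(m)|\sum_{l=0}^m|\hat v(-l)|\le2\|f\|_{H^{j+1}}\|v\|.
\]
Young's inequality gives the bound. Compactness follows by approximating $u$ and $v$ by trigonometric polynomials.
\end{proof}

Hence $L_{u,v}-\nu:H^{j+1}_+\to H^j_+$ is Fredholm of index zero for $u\in H^j_+$ and $\nu\in\C$. The operator $L_u$ is self-adjoint and bounded below, it has compact resolvent, and polynomials in $z$ form a core for it. Each $\la_n$ is continuous on $\Lp$. From $S(D+1)S^*=D$ and $ST_uT_vS^*=T_uSS^*T_v$ we get
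\begin{equation}\label{eq:key}
 L_{u,v}-\sigma u\bar v^*=S(L_{u,v}+1)S^*.
\end{equation}
For $v=\bar u$ this is a form of the commutation relation between $L_u$ and $S$ used in \cite{Ba24,Ba26}.

\subsection{Models}
\begin{definition}
A \emph{model} consists of a Hilbert space $\cH$, an isometry $V$, a unit vector $Y$ spanning $\ker V^*$, a vector $X$, and a self-adjoint operator $L$, bounded below and with compact resolvent, such that
\begin{equation}\label{eq:model}
 A:=L-\sigma XX^*=V(L+1)V^*.
\end{equation}
The equality includes domains: $h\in\Dom L$ if and only if $V^*h\in\Dom L$. Models are \emph{equivalent} if a unitary map carries one quadruple $(V,Y,X,L)$ to the other.
\end{definition}

By \eqref{eq:key}, each $u\in\Lp$ defines the model $(S,1,u,L_u)$. For any model, let $\la_n$ be the eigenvalues of $L$ and $(f_n)$ an orthonormal eigenbasis. Define $\mu_n$, $\gamma_n$ and nonresonance by \eqref{eq:mu}--\eqref{eq:nonres}. The vectors
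\[
 g_0=Y,\qquad g_n=Vf_{n-1}\quad(n\ge1)
\]
form an orthonormal basis, and $Ag_n=\mu_ng_n$. The \emph{type} $k$ of a nonresonant model is the number of $\la_n$ below $-1$.

We shall compare $L$ and $A$ through the rank-one case of Krein's spectral shift formula; see \cite[Ch.~11]{Simon}.

\begin{lemma}[Rank-one perturbations]\label{lem:krein}
Let $B$ be self-adjoint and bounded below, with compact resolvent. Let $b_n$ and $b_n'$ be the eigenvalues of $B$ and $B'=B+XX^*$, in nondecreasing order. Then $b_n\le b_n'\le b_{n+1}$, $\sum(b_n'-b_n)=\|X\|^2$, and for $\nu\notin\R$,
\[
 1+\ip{(B-\nu)^{-1}X}{X}=\prod_n\frac{b_n'-\nu}{b_n-\nu}=\bigl(1-\ip{(B'-\nu)^{-1}X}{X}\bigr)^{-1}.
\]
\end{lemma}

\section{Generating function and spectral chambers}\label{S:3}

The sequence $(\mu_n)$ is nondecreasing up to a finite permutation. So Lemma~\ref{lem:krein} gives, for every model, $(\gamma_n)\in\ell^1$ and
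\begin{gather}
 \sum_n\gamma_n=\sigma\|X\|^2,\label{eq:trace}\\
 1-\sigma\sum_n\frac{|\ip{X}{f_n}|^2}{\la_n-\nu}=\prod_n\frac{\mu_n-\nu}{\la_n-\nu}
 =\Bigl(1+\sigma\sum_n\frac{|\ip{X}{g_n}|^2}{\mu_n-\nu}\Bigr)^{-1}.\label{eq:gen}
\end{gather}

\begin{lemma}[Chambers]\label{lem:chain}
If $\sigma=1$, every model is nonresonant of type $0$, and
\begin{equation}\label{eq:c+}
 \mu_0\le\la_0<\mu_1\le\la_1<\cdots.
\end{equation}
If $\sigma=-1$, a model is nonresonant of type $0$, respectively of type $k\ge1$, if and only if
\begin{gather}
 \la_0\le\mu_0<\la_1\le\mu_1<\cdots,\qquad\text{respectively}\label{eq:c0}\\
 \la_0<\mu_1\le\la_1<\dots<\mu_k\le\la_k<\mu_0<\la_{k+1}\le\mu_{k+1}<\la_{k+2}\le\cdots.\label{eq:ck}
\end{gather}
The chain \eqref{eq:c0} holds whenever $\sigma=-1$ and $\|X\|<1$.
\end{lemma}

\begin{proof}
The lowest eigenvalue of $A$ is $\min(0,\la_0+1)$. If $\sigma=1$ it is at most $\la_0$, so $\la_0\ge0$. Then $(\mu_n)$ is nondecreasing, and interlacing gives \eqref{eq:c+}.

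Let $\sigma=-1$. If $\mu_p=\mu_q$ with $p\ne q$, then by interlacing some $\la_n$ equals both, which is a resonance. So for a nonresonant model of type $k$, the eigenvalues of $A$ in increasing order are $\mu_1,\dots,\mu_k,\mu_0,\mu_{k+1},\dots$. Interlacing and \eqref{eq:nonres} give the stated chain. The converse is clear.

If $\|X\|<1$, then $\min(0,\la_0+1)-\la_0<1$, so $\la_0>-1$. Hence $(\mu_n)$ is nondecreasing and all $\gamma_n\le0$. By \eqref{eq:trace}, $\la_{n+1}-\mu_n=1+\gamma_n+\gamma_{n+1}>0$.
\end{proof}

In each chain $\gamma_n=\eps_n|\gamma_n|$. The inequalities defining $\cP_k$ say precisely that the sequence $\la_n(\zeta)$ of \eqref{eq:lazeta} satisfies the chain of type $k$.

Consider any sequence satisfying one of the chains, with $(\gamma_n)\in\ell^1$. Since $\la_n-n$ and $\mu_n-n$ have the same finite limit, there is $\delta>0$ with
\begin{equation}\label{eq:sep}
 |\la_n-\la_p|,\ |\mu_n-\mu_p|,\ |\la_n-\mu_p|\ \ge4\delta\qquad(n\ne p).
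\end{equation}
Define $\kappa_n$ by \eqref{eq:Phi}, and let $\kappa_n'=\prod_{p\ne n}\frac{\la_p-\mu_n}{\mu_p-\mu_n}$. In both products the $p$-th factor and its inverse have modulus at most $1+|\gamma_p|/4\delta$. That factor is negative exactly when $p=0$ and $1\le n\le k$. Therefore, with $C$ independent of $n$,
\begin{equation}\label{eq:kappa}
 C^{-1}\le\sigma\eps_n\kappa_n\le C,\qquad C^{-1}\le\sigma\eps_n\kappa_n'\le C.
\end{equation}

\begin{lemma}[Transition matrix]\label{lem:U}
Let $L$ and $A=L-\sigma XX^*$ be self-adjoint, with orthonormal eigenbases $(f_n)$, $(g_n)$ and with eigenvalues $(\la_n)$, $(\mu_n)$ as in the preceding paragraph. Put $\zeta_n=\ip{X}{f_n}/\sqrt{|\kappa_n|}$. Then
\[
 \gamma_n=\eps_n|\zeta_n|^2,\qquad|\ip{g_n}{f_n}|^2=\kappa_n\kappa_n'>0.
\]
If the phases are such that $\ip{g_n}{f_n}>0$ for all $n$, then $g_n=f_n$ whenever $\zeta_n=0$, and
\begin{equation}\label{eq:U}
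 \ip{g_p}{f_n}=U_{np}(\zeta):=\sqrt{|\kappa_n\kappa_p'|}\times
 \begin{cases}1,&n=p,\\[2pt]\dfrac{\eps_p\zeta_n\overline{\zeta_p}}{\la_n-\mu_p},&n\ne p.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Write $X_n=\ip{X}{f_n}$ and $Z_n=\ip{X}{g_n}$. Identity \eqref{eq:gen} holds by Lemma~\ref{lem:krein}, and its residues give $|X_n|^2=\sigma\gamma_n\kappa_n$ and $|Z_n|^2=\sigma\gamma_n\kappa_n'$. Evaluating $\ip{(L-A)g_p}{f_n}$ gives
\begin{equation}\label{eq:cauchy}
 (\la_n-\mu_p)\ip{g_p}{f_n}=\sigma\overline{Z_p}X_n.
\end{equation}
If $\gamma_n\ne0$, the case $p=n$ yields $|\ip{g_n}{f_n}|^2=\kappa_n\kappa_n'$. If $\gamma_n=0$, then $Z_n=0$, so $Lg_n=\la_ng_n$ and $g_n$ is parallel to $f_n$. In that case $\kappa_n\kappa_n'=1$ by inspection. Finally, when $\ip{g_p}{f_p}>0$, the diagonal case of \eqref{eq:cauchy} gives $\sigma\overline{Z_p}=\eps_p\overline{\zeta_p}\sqrt{|\kappa_p'|}$, which also holds if $\zeta_p=0$. Inserting this into \eqref{eq:cauchy} proves \eqref{eq:U}.
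\end{proof}

In a nonresonant model, $g_n$ depends only on $f_{n-1}$. So the conditions $\ip{g_n}{f_n}>0$ fix the phases of $f_0,f_1,\dots$ one after another. We adopt this normalization from now on, and call the resulting $\zeta\in\cP_k$ the \emph{coordinates} of the model. For a potential $u$ they equal $\Phi(u)$.

\begin{lemma}[Density of nonresonant potentials]\label{lem:dense}
For every $s\ge0$, $\cO\cap H^s_+$ is dense in $H^s_+$.
\end{lemma}

\begin{proof}
It suffices to approximate $u\in H^s_+$ with $\hat u(l)\ne0$ for all $l\ge0$. The operators $D+\sigma tT_uT_{\bar u}$ form a self-adjoint analytic family of type (A) with compact resolvent. By Rellich's theorem \cite[Thm.~VII.3.9]{Kato}, their eigenvalues are given by real analytic functions $\Lambda_j(t)$, $t\in\R$, with
\[
 \Lambda_j(0)=j,\qquad\Lambda_j'(0)=\sigma\sum_{l\le j}|\hat u(l)|^2.
\]
Thus none of the functions $\Lambda_i$ and $\Lambda_i-\Lambda_j-1$ vanishes identically. Hence $\sqrt t\,u\in\cO$ for all but countably many $t>0$.
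\end{proof}

\section{The Birkhoff map and its inverse}\label{S:4}

\subsection{Classification of models}
Let $(e_n)$ be the canonical basis of $\ell^2$.

\begin{proposition}\label{prop:class}
The coordinates give a bijection from the equivalence classes of nonresonant models of type $k$ onto $\cP_k$. The class with coordinates $\zeta$ is represented on $\ell^2$ by
\begin{equation}\label{eq:canon}
 Le_n=\la_n(\zeta)e_n,\quad X=(\sqrt{|\kappa_n|}\,\zeta_n)_n,\quad Y=U(\zeta)e_0,\quad Ve_n=U(\zeta)e_{n+1}.
\end{equation}
Here $X,Y\in\ell^2$ and $V\in\mathcal B(\ell^2)$ are real analytic functions of $\zeta\in\cP_k$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:U}, a model with coordinates $\zeta$ takes the form \eqref{eq:canon} in the basis $(f_n)$. This proves injectivity.

Given $\zeta\in\cP_k$, define $L$ and $X$ by \eqref{eq:canon}, and set $A=L-\sigma XX^*$. Expand the finite products $\prod_{n\le N}\frac{\mu_n-\nu}{\la_n-\nu}$ in partial fractions. The partial products of the $\kappa_n$ are uniformly bounded, so dominated convergence gives
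\[
 \prod_n\frac{\mu_n-\nu}{\la_n-\nu}=1-\sum_n\frac{\gamma_n\kappa_n}{\la_n-\nu}=1-\sigma\ip{(L-\nu)^{-1}X}{X}.
\]
Comparing zeros and poles with Lemma~\ref{lem:krein}, we find that the eigenvalues of $A$ are the $\mu_n$, each simple. By Lemma~\ref{lem:U} we may choose unit eigenvectors $g_n$ with $\ip{g_n}{e_n}>0$. Put $Y=g_0$ and $Ve_n=g_{n+1}$. The self-adjoint operators $A$ and $V(L+1)V^*$ have the same eigenbasis and eigenvalues, so they coincide. We have built a model with coordinates $\zeta$.

The map $\zeta\mapsto(\gamma_n)\in\ell^1$ is a continuous quadratic polynomial. On a small complex $\ell^1$-ball, \eqref{eq:sep} persists with a smaller $\delta$. There the functions $\kappa_n$, $\kappa_n'$ and $(\la_n-\mu_p)^{-1}$, $n\ne p$, are holomorphic and uniformly bounded. By \eqref{eq:kappa}, so are the square roots of $\sigma\eps_n\kappa_n$ and $\sigma\eps_n\kappa'_n$ on a smaller ball. Hence $X$ is analytic in $\ell^2$, the diagonal of $U$ is analytic in $\ell^\infty$, and the rest of $U$ is analytic in the Hilbert--Schmidt class.
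\end{proof}

\subsection{The unitary part and the singular set}
Consider any model. By Wold's decomposition \cite[\S I.1]{SNF}, $E=\lim V^mV^{*m}$ (a strong limit) is an orthogonal projection commuting with $V$. The operator $V$ is unitary on $\Ran E$, and $(V^jY)_{j\ge0}$ is an orthonormal basis of $\ker E$. We identify $\ker E$ with $\Lp$ through $V^jY=z^j$, and set
\[
 u=(1-E)X=\sum_{j\ge0}\ip{X}{V^jY}z^j,\qquad d=\dim\Ran E.
\]
We call $d$ the \emph{defect} of the model.

\begin{proposition}[Defect and mass]\label{prop:wold}
If $\sigma=1$, then $d=0$. If $\sigma=-1$, then $d$ is finite, and $\Ran E$ has an orthonormal basis $x_1,\dots,x_d$ such that
\[
 Vx_i=\alpha_ix_i,\qquad X=u+x_1+\dots+x_d,
\]
with distinct unimodular $\alpha_i$. In both cases
\begin{equation}\label{eq:defect}
 \|X\|^2=\|u\|^2+d.
\end{equation}
If $\Ran E\subset\Dom L$, in particular if $d=0$, the compression of $L$ to $\Lp$ is $L_u$.
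\end{proposition}

\begin{proof}
Iterating \eqref{eq:model}, we get for $h\in\Dom L$ and $m\ge1$
\begin{equation}\label{eq:iter}
 \ip{Lh}{h}=\ip{LV^{*m}h}{V^{*m}h}+\sum_{j<m}\Bigl(\|V^{*(j+1)}h\|^2+\sigma|\ip{h}{V^jX}|^2\Bigr).
\end{equation}
The first term on the right is bounded below uniformly in $m$, and $\|V^{*j}h\|\ge\|Eh\|$. Hence
\[
 \|Eh\|^2\le\frac{C_h}{m}-\frac{\sigma}{m}\sum_{j<m}|\ip{h}{V^jX}|^2.
\]
For $\sigma=1$ this gives $E=0$. For $\sigma=-1$, sum over $h=f_0,\dots,f_n$, apply Bessel's inequality, and let $m\to\infty$ and then $n\to\infty$. The result is $d=\tr E\le\|X\|^2$.

Let $\sigma=-1$ and let $x$ be a unit eigenvector of $V$. For large $t>0$ we have $(A+t)^{-1}V=V(L+1+t)^{-1}$, so $\ip{(A+t)^{-1}x}{x}=\ip{(L+1+t)^{-1}x}{x}$. The resolvent identity for $L$ and $A$ then gives
\[
 \ip{(L+t)^{-1}(L+1+t)^{-1}x}{x}=\ip{(A+t)^{-1}x}{X}\ip{(L+t)^{-1}X}{x}.
\]
Multiplying by $t^2$ and letting $t\to\infty$, we obtain $|\ip{X}{x}|=1$. The eigenvalues of $V$ are therefore simple, since a larger eigenspace would contain a unit vector orthogonal to $X$. Normalizing by $\ip{X}{x_i}=1$ gives the basis and \eqref{eq:defect}.

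If $h$ is a polynomial in $z$, then $V^{*m}h=0$ for large $m$, so $h\in\Dom L$. Applying \eqref{eq:iter} to our model and to $(S,1,u,L_u)$ gives $\ip{Lh}{h}=\ip{L_uh}{h}$. If $\Ran E\subset\Dom L$, then $LE$ is bounded, so the compression of $L$ to $\Lp$ is self-adjoint. By polarization it agrees with $L_u$ on a core of $L_u$, and the two are equal.
\end{proof}

For $\zeta\in\cP_k$, let $\Psi(\zeta)$ and $d(\zeta)$ be the function $u$ and the defect of the model \eqref{eq:canon}. The \emph{singular set} is
\[
 \Sigma_k=\{\zeta\in\cP_k:d(\zeta)\ge1\}.
\]

\begin{corollary}[Bijectivity]\label{cor:bij}
The map $\Phi:\cO_k\to\cP_k\setminus\Sigma_k$ is a bijection with inverse $\Psi$. The Fourier coefficients of $\Psi(\zeta)$ are real analytic on all of $\cP_k$, and
\begin{equation}\label{eq:massPsi}
 \|\Psi(\zeta)\|^2=\sigma\sum_n\eps_n|\zeta_n|^2-d(\zeta).
\end{equation}
If $\sigma=1$, then $\Sigma_0=\emptyset$. If $\sigma=-1$, the open unit ball of $\Lp$ lies in $\cO_0$, and $\Phi$ maps it onto the open unit ball of $\ell^2$.
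\end{corollary}

\begin{proof}
By Proposition~\ref{prop:wold}, a model is equivalent to that of a potential exactly when $d=0$, and the potential is then $u$. Together with Proposition~\ref{prop:class}, \eqref{eq:trace} and \eqref{eq:defect}, this proves all but the last sentence. If $\sigma=-1$ and $\|u\|<1$, then $u\in\cO_0$ by Lemma~\ref{lem:chain}, and $\|\Phi(u)\|_{\ell^2}=\|u\|$. If $\|\zeta\|_{\ell^2}<1$, then $\zeta\in\cP_0$, and \eqref{eq:massPsi} forces $d(\zeta)=0$.
\end{proof}

\section{Analyticity of the Birkhoff map on \texorpdfstring{$H^s_+(\T)$}{Hs+}}\label{S:5}

Fix $u_0\in\cO_k$, with eigenvalues $\la_n^0$, and take $\delta$ as in \eqref{eq:sep}. Let $\cN$ be a small ball centered at $(u_0,\bar u_0)$ in the complex Hilbert space of pairs $(u,v)$ with $u,\bar v\in\Lp$. It will be shrunk finitely many times. Constants are independent of $n$ and of $(u,v)\in\cN$. We write $L=L_{u,v}$, $A=S(L+1)S^*$ and $R(\nu)=(L-\nu)^{-1}$, and call the points with $v=\bar u$ real.

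\subsection{Uniform resolvent bounds}

\begin{lemma}[Square function estimate]\label{lem:res}
There are $\eta\ge1$ and $\cN$ such that the points $\nu_n=n+i\eta$ and the annuli $\mathcal A_n=\{\delta/2\le|\nu-\la_n^0|\le2\delta\}$ lie in the resolvent set of $L$, and
\begin{equation}\label{eq:square}
 \sum_{n\ge0}\bigl(\|R(\nu_n)w\|^2+\|R(\nu_n)^*w\|^2\bigr)\le C\|w\|^2,\qquad w\in\Lp.
\end{equation}
For $\nu\in\mathcal A_n$ one has $R(\nu)=B_n(\nu)R(\nu_n)=R(\nu_n)B_n(\nu)$, with $\|B_n(\nu)\|\le C$.
\end{lemma}

\begin{proof}
The free resolvent $R^0_n=(D-\nu_n)^{-1}$ is given by
\[
 R_n^0w(x)=\int_\T G_\eta(x-y)e^{in(x-y)}w(y)\frac{dy}{2\pi},\qquad
 G_\eta(x)=\frac{2\pi i\,e^{-\eta x}}{1-e^{-2\pi\eta}}\quad(0<x<2\pi).
\]
Since $|G_\eta|\le7$, Bessel's inequality in $y$ gives
\begin{equation}\label{eq:bessel}
 \sum_n|R_n^0w(x)|^2\le49\|w\|^2\qquad\text{for every }x.
\end{equation}
Also $G_\eta\to0$ almost everywhere as $\eta\to\infty$. By dominated convergence we can fix $\eta$, and then $\cN$, so that the kernel $v(x)G_\eta(x-y)u(y)$ has Hilbert--Schmidt norm at most $\frac12$. Then $\|vR_n^0(ug)\|\le\frac12\|g\|$ for all $n$.

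Suppose $f\in H^1_+$ and $(L-\nu_n)f=w$. With $g=T_vf$ we have $f=R_n^0w-\sigma R_n^0(ug)$. Thus $\|g\|\le\|vf\|\le\|vR_n^0w\|+\frac12\|g\|$, and so
\[
 \|f\|\le\|R_n^0w\|+7\|u\|\|g\|\le\|R_n^0w\|+14\|u\|\,\|vR_n^0w\|.
\]
Hence $L-\nu_n$ is injective, and it is invertible because its index is zero. Squaring, summing and using \eqref{eq:bessel} gives the first half of \eqref{eq:square}. The same argument applies to $R(\nu_n)^*=(L_{\bar v,\bar u}-\bar\nu_n)^{-1}$.

For $\nu\in\mathcal A_n$ we have $|\nu-\nu_n|\le C$ and
\[
 L-\nu=\bigl(1-(\nu-\nu_n)R(\nu_n)\bigr)(L-\nu_n).
\]
At the center of $\cN$ the first factor has inverse $1+(\nu-\nu_n)R(\nu)$, and $\|R(\nu)\|\le2/\delta$ by self-adjointness. The maps $(u,v)\mapsto R(\nu_n)$ are holomorphic and uniformly bounded, hence uniformly Lipschitz on a smaller ball. So, after shrinking $\cN$, the first factor has a uniformly bounded inverse $B_n(\nu)$ throughout $\cN$.
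\end{proof}

Let $P_n$ be the Riesz projector of $L$ for the circle $\Gamma_n=\{|\nu-\la^0_n|=\delta\}$. It is holomorphic on $\cN$, has rank one by continuity, and satisfies
\begin{equation}\label{eq:Psq}
 \sum_n\bigl(\|P_nw\|^2+\|P_n^*w\|^2\bigr)\le C\|w\|^2.
\end{equation}
The eigenvalue $\la_n=\tr(LP_n)$ is holomorphic, and $|\la_n-\la_n^0|<\delta$. At a real point it is the $n$-th eigenvalue of $L_u$, because the latter is continuous and cannot cross $\Gamma_n$ along the segment $[u_0,u]$. By \eqref{eq:sep}, the differences $\la_n-\mu_p$ ($n\ne p$) and $\mu_p-\mu_0$ ($p\ge1$) keep their signs at real points. Hence \emph{$\cO_k$ is open in $\Lp$}.

Define $\mu_n$ and $\gamma_n$ on $\cN$ by \eqref{eq:mu}, and set
\[
 Q_0=\ip{\cdot}{1}1,\qquad Q_n=SP_{n-1}S^*\quad(n\ge1),\qquad a_n=\tr(P_nQ_n).
\]
Each $Q_n$ is a rank-one projector with $AQ_n=\mu_nQ_n$.

\begin{lemma}[Summability]\label{lem:sum}
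After shrinking $\cN$, there is $c>0$ such that $\re a_n\ge c$ for all $n$, and
\[
 \sum_n\bigl(\|P_n-Q_n\|+|a_n-1|+|\gamma_n|\bigr)\le C.
\]
\end{lemma}

\begin{proof}
Since $\gamma_n(u_0)\to0$, for large $n$ the circle $\Gamma_n-1$ is homotopic to $\Gamma_{n-1}$ within $\mathcal A_{n-1}$. On $\Gamma_n$ we then have
\[
 (A-\nu)^{-1}=SR(\nu-1)S^*-\nu^{-1}Q_0,
\]
so $Q_n$ is the Riesz projector of $A$ for $\Gamma_n$. By \eqref{eq:key},
\[
 R(\nu)-(A-\nu)^{-1}=-\sigma R(\nu)\,u\bar v^*\,(A-\nu)^{-1}.
\]
Integrating over $\Gamma_n$ and using Lemma~\ref{lem:res}, we get
\[
 \|P_n-Q_n\|\le C\|R(\nu_n)u\|\bigl(\|R(\nu_{n-1})^*S^*\bar v\|+n^{-1}\bigr).
\]
Both factors are bounded in $\ell^2$ by \eqref{eq:square}. The finitely many remaining terms are bounded, so $\sum\|P_n-Q_n\|\le C$.

Next, $|a_n-1|=|\tr((P_n-Q_n)Q_n)|\le C\|P_n-Q_n\|$. At the center of $\cN$ we have $a_n=\kappa_n\kappa_n'$, which is bounded below by \eqref{eq:kappa}. The $a_n$ are uniformly Lipschitz, so $\re a_n\ge c$ on a smaller ball. Finally,
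\[
 \gamma_na_n=\tr\bigl(P_n(L-A)Q_n\bigr)=\sigma\ip{P_nu}{Q_n^*\bar v},
\]
and this is bounded in $\ell^1$ by \eqref{eq:Psq}.
\end{proof}

\subsection{The eigenfunction transform}
Define linear functionals on $\Lp$, depending holomorphically on $(u,v)\in\cN$, by
\[
 \ell_0=a_0^{-1/2}\ip{P_0\,\cdot}{1},\qquad\ell_n=a_n^{-1/2}\ell_{n-1}S^*P_n\quad(n\ge1),
\]
and put $\cF w=(\ell_n(w))_{n\ge0}$. At real points $a_n^{1/2}=\ip{g_n}{f_n}$, so $\ell_n=\ip{\cdot}{f_n}$ by induction.

\begin{proposition}\label{prop:F}
Let $j\in\N_0$ and $0\le r\le j+1$. Then $\cF$ is holomorphic from $\{(u,v)\in\cN:u\in H^j_+\}$, with the $H^j\times L^2$ topology, to $\mathcal B(H^r_+,h^r)$. At real points it is an isomorphism $H^r_+\to h^r$.
\end{proposition}

\begin{proof}
We have $\ell_n=\ell_nP_n$, and hence $\ell_{n-1}S^*Q_n=\ell_{n-1}S^*$. Therefore
\[
 \ell_n=a_n^{-1/2}\ell_{n-1}S^*(1+P_n-Q_n),\qquad
 \|\ell_n\|\le|a_n|^{-1/2}\bigl(1+\|P_n-Q_n\|\bigr)\|\ell_{n-1}\|.
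\]
Lemma~\ref{lem:sum} gives $\|\ell_n\|\le C$. Thus $|\ell_n(w)|\le C\|P_nw\|$, and $\cF:\Lp\to\ell^2$ is uniformly bounded by \eqref{eq:Psq}.

For $w\in H^{j+1}_+$ we have $\ell_n(L^{j+1}w)=\la_n^{j+1}\ell_n(w)$, with $|\la_n-n|\le C$. By Lemma~\ref{lem:rel}, $\cF:H^{j+1}_+\to h^{j+1}$ is then bounded in terms of $\|u\|_{H^j}$. Interpolation gives the same for all $r\in[0,j+1]$, and holomorphy follows from that of the $\ell_n$.

At a real point $\cF:\Lp\to\ell^2$ is unitary. For large $t$, $(L_u+t)^{j+1}:H^{j+1}_+\to\Lp$ is an isomorphism by Lemma~\ref{lem:rel}. So $\cF:H^{j+1}_+\to h^{j+1}$ is an isomorphism, and we interpolate $\cF^{-1}$.
\end{proof}

\begin{theorem}[Analytic diffeomorphism]\label{thm:diffeo}
The set $\Sigma_k$ is closed in $\cP_k$. For every $s\ge0$, $\Phi:\cO_k\cap H^s_+\to(\cP_k\setminus\Sigma_k)\cap h^s$ is a real analytic diffeomorphism.
\end{theorem}

\begin{proof}
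By Lemma~\ref{lem:sum}, the products $\kappa_n=\prod_{p\ne n}(1-\gamma_p/(\la_p-\la_n))$ are holomorphic and uniformly bounded on $\cN$. By \eqref{eq:kappa}, after shrinking $\cN$, the sequence $m=((\sigma\eps_n\kappa_n)^{-1/2})_n$ is a holomorphic function with values in the invertible elements of $\ell^\infty$. At real points $\Phi(u)=m\,\cF u$. Proposition~\ref{prop:F} with $j=\lfloor s\rfloor$ shows that $\Phi$ is real analytic from $\cO_k\cap H^s_+$ to $h^s$.

Conversely, suppose $u\in\cO_k$ and $\Phi(u)\in h^s$. If $u\in H^i_+$ for an integer $i$, Proposition~\ref{prop:F} gives $u=\cF^{-1}(m^{-1}\Phi(u))\in H_+^{\min(s,i+1)}$. By induction $u\in H^s_+$. With Corollary~\ref{cor:bij}, this proves that the map in the statement is bijective.

Its differential, a real linear map from $H^s_+$ to $h^s$, is
\[
 \dd\Phi(u)h=m\,\cF h+m\,(\dd\cF[h])u+(\dd m[h])\,\cF u.
\]
The first term is an isomorphism. The third is compact, since multiplication by a fixed element of $h^s$ is compact from $\ell^\infty$ to $h^s$. For the second, consider the operator $h\mapsto(\dd\cF[h])w$ from $H^s_+$ to $h^s$. Its norm is at most $C\|w\|_{H^s}$. If $w\in H^{j+1}_+$, it maps boundedly into $h^{j+1}$, so it is compact because $j+1>s$. By density it is compact for $w=u$.

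Thus $\dd\Phi(u)$ is Fredholm of index zero. By Corollary~\ref{cor:bij}, each $\hat u(l)$ is a differentiable function of $\Phi(u)$. So $\dd\Phi(u)h=0$ implies $\hat h(l)=0$ for all $l$. Hence $\dd\Phi(u)$ is invertible, and the analytic inverse function theorem applies. In particular $\Phi(\cO_k)=\cP_k\setminus\Sigma_k$ is open in $\ell^2$.
\end{proof}

\section{Finite-gap models, the symplectic form and the singular set}\label{S:6}

\subsection{Finite-gap models}
Let $\zeta\in\cP_k\cap\C^{N+1}$, and keep the notation of Proposition~\ref{prop:wold}. Since $g_n=f_n$ for $n>N$, the space
\[
 W=\spn(f_0,\dots,f_N)=\spn(g_0,\dots,g_N)
\]
contains $X$ and $Y$ and is invariant under $V^*$. Put $W_0=\spn(f_0,\dots,f_{N-1})$ and $\psi=f_N$. For $d=0$, the structure below is that of the finite-gap potentials of \cite{Ba25,Ba26}.

\begin{lemma}\label{lem:fg}
The vectors $x_i$ lie in $W_0$, so $d\le N$. The vector $\psi$ is a Blaschke product of degree $N-d$. That is, on $\T$,
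\[
 \psi=e^{i\vartheta}z^{N-d}\,\overline{\sfq}/\sfq,\qquad\sfq(z)=\prod_{l=1}^{N-d}(1-w_lz),\qquad|w_l|<1.
\]
The spaces $W_0\cap\Lp$ and $W\cap\Lp$ consist of the quotients $\sfp/\sfq$, where $\sfp$ is a polynomial of degree $<N-d$ and $\le N-d$ respectively. Moreover $u\in W\cap\Lp$,
\begin{equation}\label{eq:det}
 \det(1-zV^*|_W)=\sfq(z)\prod_{i=1}^d(1-\bar\alpha_iz),
\end{equation}
and
\begin{equation}\label{eq:psi}
 \bar\psi D\psi+\sigma|u|^2=\la_N\qquad\text{on }\T.
\end{equation}
\end{lemma}

\begin{proof}
The vectors $V^j\psi=f_{N+j}$ are orthonormal. The numbers $|\ip{V^j\psi}{x_i}|$ do not depend on $j$, so they vanish. Hence $x_i\in W_0$ and $\psi\in\Lp$. Orthonormality of $(z^j\psi)_j$ means that $\psi$ is inner, and $\Lp\ominus\psi\Lp=W_0\cap\Lp$ has dimension $N-d$. The descriptions of $\psi$, of the two spaces, and of the eigenvalues of $S^*$ on them are standard facts on finite-dimensional model spaces \cite{GMR}. Since $u=X-\sum x_i\in W$ is orthogonal to $z\psi\Lp$, we have $\bar u\psi\in\Lp$. So $L_u\psi=D\psi+\sigma|u|^2\psi$. On the other hand $L_u\psi=\la_N\psi$ by the last part of Proposition~\ref{prop:wold}.
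\end{proof}

\subsection{The symplectic form}

\begin{proposition}\label{prop:sympl}
For both signs, \eqref{eq:sympl} holds on $\cO_k$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:diffeo}, $\Psi^*\Omega$ is a continuous two-form on $\cP_k\setminus\Sigma_k$. By density it suffices to compute its restriction to $\C^{N+1}$, at points with $\zeta_n=|\zeta_n|e^{i\theta_n}\ne0$ for all $n\le N$. There $d=0$, and $u$, $f_n$ and $\sfq$ depend smoothly on $\zeta$. Introduce the one-forms $\beta_n=\im\ip{\dd f_n}{f_n}$, with $\beta_{-1}=0$.

\emph{Step 1.} This step adapts the computation of the angles of the Gelfand--Tsetlin system \cite{GS}. Put $f_n'=e^{i\theta_n}f_n$ and $g_n'=e^{i\theta_n}g_n$. By \eqref{eq:U}, the vectors $u$ and $g_p'$ have real coordinates in the basis $(f'_n)$ of $W$. If $h=\sum h_nf_n'$ with real functions $h_n$, then
\[
 \im\ip{\dd h}{h}=\sum_{n,p}h_nh_p\im\ip{\dd f_n'}{f_p'},
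\]
which is linear in $hh^*$. Restricting \eqref{eq:key} to $W$ gives $\sigma uu^*=\sum_{n\le N}(\la_nf_n'f_n'^*-\mu_ng_n'g_n'^*)$. Therefore
\begin{align}
 \sigma\im\ip{\dd u}{u}&=\sum_{n\le N}\bigl(\la_n(\beta_n+\dd\theta_n)-\mu_n(\beta_{n-1}+\dd\theta_n)\bigr)\notag\\
 &=\sum_{n\le N}\eps_n\im(\overline{\zeta_n}\,\dd\zeta_n)+\la_N\beta_N-\sum_{n<N}\beta_n.\label{eq:oneform}
\end{align}

\emph{Step 2: $\beta_N=0$.} The functions $q_j=z^j/\sfq$, $0\le j\le N$, form a basis of $W$. Write $f_0\wedge\dots\wedge f_{N-1}=c\,q_0\wedge\dots\wedge q_{N-1}$. Multiplication by $z$ gives $g_1\wedge\dots\wedge g_N=c\,q_1\wedge\dots\wedge q_N$. The $q_0$-coordinate of $g_0=1$ is $1$, and the $q_N$-coordinate of $\psi$ is $e^{i\vartheta}$. Hence
\[
 f_0'\wedge\dots\wedge f_N'=e^{i\vartheta}g_0'\wedge\dots\wedge g_N'.
\]
The two bases differ by a real matrix, so $e^{i\vartheta}=\pm1$ is locally constant.

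Let $\p_1,\p_2$ be constant real vector fields on $\C^{N+1}$. Then $\p_l\psi=i\phi_l\psi$, where $\phi_l=-2\im(\p_l\sfq/\sfq)$. Since $\p_l\sfq/\sfq$ is holomorphic in the disk and vanishes at $0$, $\phi_l$ has mean zero. Thus $\beta_N=0$. Differentiating \eqref{eq:psi} gives $\p_x\phi_l+2\sigma r_l=\p_l\la_N$, with $r_l=\re(\bar u\,\p_lu)$. Hence
\begin{equation}\label{eq:phi}
 \phi_l=-2\sigma\p_x^{-1}r_l.
\end{equation}

\emph{Step 3.} The exterior derivative of $\im\ip{\dd h}{h}$, evaluated on $(\p_1,\p_2)$, is $-2\im\ip{\p_1h}{\p_2h}$. So \eqref{eq:oneform} yields
\[
 \sigma\im\ip{\p_1u}{\p_2u}+J=\sum_n\eps_n\im(\p_1\zeta_n\overline{\p_2\zeta_n}),\qquad
 J=\im\sum_{n<N}\ip{\p_1f_n}{\p_2f_n}.
\]
Expand $J$ in the basis $(f_p)$. The terms with $p<N$ do not contribute, because the matrices $(\ip{\p_lf_n}{f_p})_{n,p<N}$ are skew-Hermitian and so have a real Hilbert--Schmidt inner product. For $p=N+j$ we have $\ip{\p_lf_n}{z^j\psi}=-\ip{f_n}{i\phi_lz^j\psi}$. The function $\phi_lz^j\psi=-iz^j\p_l\psi$ lies in $\Lp$, and its projection onto $W_0=\Lp\ominus\psi\Lp$ is $\psi(1-\Pi)(z^j\phi_l)$. Consequently
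\begin{align*}
 J&=\im\sum_{j\ge0}\ip{(1-\Pi)(z^j\phi_2)}{(1-\Pi)(z^j\phi_1)}\\
 &=\im\sum_{m\ge1}m\,\hat\phi_1(m)\overline{\hat\phi_2(m)}=\tfrac12\ip{\phi_1}{\p_x\phi_2}.
\end{align*}
By \eqref{eq:phi}, $J=2\ip{\p_x^{-1}r_1}{r_2}$. This proves \eqref{eq:sympl}.
\end{proof}

\subsection{The size of the singular set}
We use the following properties of semialgebraic sets \cite[Ch.~2]{BCR}. Sets defined by first-order formulas in semialgebraic data are semialgebraic. Each is a finite union of smooth submanifolds. Semialgebraic maps do not increase dimension, and the dimension of the source is at most that of the image plus the largest dimension of a fiber.

\begin{proposition}[Codimension two]\label{prop:codim}
Let $\sigma=-1$. The set $\Sigma_k\cap\C^{N+1}$ is semialgebraic, of real dimension at most $2N$.
\end{proposition}

\begin{proof}
Fix $1\le d\le N$. To a point $\zeta\in\cP_k\cap\C^{N+1}$ of defect $d$ we attach the data $(\sfp,\sfq,\alpha,c)$. Here $u=\sfp/\sfq$ as in Lemma~\ref{lem:fg}, $\alpha=(\alpha_i)$ lists the eigenvalues of $V$ in any order, and $c_i=\ip{Lx_i}{x_i}\in\R$. Let $\mathcal Z$ be the set of all tuples $(\zeta,\sfp,\sfq,\alpha,c)$ so obtained.

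The set $\mathcal Z$ is semialgebraic. Indeed, by \eqref{eq:canon} the entries of $X$, $Y$, $L|_W$ and $V^*|_W$ are semialgebraic in $\zeta$. The $x_i$ are the eigenvectors of $V^*|_W$ with unimodular eigenvalues, $\sfq$ is given by \eqref{eq:det}, and $u(z)=\ip{(1-zV^*|_W)^{-1}X}{Y}$. It remains to show that $\dim\mathcal Z\le2N$.

The triple $(u,\alpha,c)$ determines $\zeta$. To see this, note that it determines $V$, $Y$, $X$ and the compression $L_u$ of $L$. Applying \eqref{eq:model} to $x_i$ gives
\begin{equation}\label{eq:Lx}
 (1-\bar\alpha_iV)Lx_i=x_i-X.
\end{equation}
As $\ker(1-\bar\alpha_iV)=\C x_i$, this equation and $c_i$ determine $Lx_i$. So the whole model is determined. In particular the part of $\mathcal Z$ where $u=0$ has dimension at most $2d\le2N$.

Now suppose $u\ne0$. By \eqref{eq:Lx}, $u\in(1-\bar\alpha_iz)\Lp$, so $\sfp(\alpha_i)=0$ for each $i$. Thus $u$ vanishes somewhere on the circle, and \eqref{eq:psi} becomes
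\[
 |u|^2=\bar\psi D\psi-\min_\T\bar\psi D\psi.
\]
The right side depends only on $\sfq$. Hence $\sfq$ determines $|\sfp|$ on the circle, and so the nonzero roots of $\sfp$ up to reflection in the circle. Since $\deg\sfp\le N-d$, this leaves finitely many choices for $\sfp$ up to a unimodular factor, and finitely many for $\alpha$. The fibers of the projection to $\sfq$ therefore have dimension at most $1+d$. So this part of $\mathcal Z$ has dimension at most $2(N-d)+1+d\le2N$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Openness of $\cO_k$ was shown in Section~\ref{S:5}, and density is Lemma~\ref{lem:dense}. Theorem~\ref{thm:B}(ii), which holds for both signs, combines Lemma~\ref{lem:U}, \eqref{eq:trace}, Theorem~\ref{thm:diffeo} and Proposition~\ref{prop:sympl}. Part (iii) follows from Proposition~\ref{prop:codim}, since $\Sigma_k$ is relatively closed and finitely supported sequences are dense in $h^s$. Theorem~\ref{thm:A} is the case $k=0$, where $\sigma\eps_n\equiv1$, together with Corollary~\ref{cor:bij}.
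\end{proof}

\section{Linearization of the flow and long-time dynamics}\label{S:7}

We use two facts from \cite{Ba24}, valid for both signs; see also \cite[Prop.~2.1]{CL}. First, each smooth $u_0\in\Lp$ has a unique maximal smooth solution, whose $H^2$ norm is unbounded near any finite endpoint of its lifespan. Second, smooth solutions satisfy the Lax equation
\[
 \p_tL_u=[\mathcal B_u,L_u],\qquad
 \mathcal B_u=\sigma(T_{\p_xu}T_{\bar u}-T_uT_{\p_x\bar u})+i(T_uT_{\bar u})^2.
\]

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $u$ be a smooth solution with $u_0\in\cO_k$. The spectrum of $L_u$ is conserved, so $u(t)\in\cO_k$. By Section~\ref{S:5}, $f_n$ is $C^1$ in time with values in $\Lp$. The same then holds in every $H^j_+$, because $f_n=(\la_n+c)^j(L_u+c)^{-j}f_n$ for large $c$.

Consider the symmetric operator $K_u=D^2+2\sigma T_uDT_{\bar u}$, and put $\nabla=\p_t+iK_u$. Expanding $L_u^2$ shows that $-iK_u=\mathcal B_u-iL_u^2$, so $\nabla$ commutes with $L_u$. Since $T_{\bar u}Sf-ST_{\bar u}f$ is a constant function, $K_uS=S(K_u+2L_u+1)$. Together with \eqref{CS}, this gives
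\begin{gather*}
 \nabla u=0,\qquad\nabla1=0,\qquad\nabla S=S\bigl(\nabla+i(2L_u+1)\bigr),\\
 \tfrac{d}{dt}\ip{f}{g}=\ip{\nabla f}{g}+\ip{f}{\nabla g}.
\end{gather*}
The spectrum is simple and $\|f_n\|=1$, so $\nabla f_n=ib_nf_n$ with $b_n(t)$ real. The logarithmic derivative of $\ip{g_n}{f_n}$ is then $-ib_0$ for $n=0$, and $i(b_{n-1}+2\la_{n-1}+1-b_n)$ for $n\ge1$. It is also real, by \eqref{eq:gauge}, so it vanishes. Hence $b_n=\omega_n$, and $\frac d{dt}\ip{u}{f_n}=-i\omega_n\ip{u}{f_n}$. In other words, $\Phi(u(t))=\Theta_t\Phi(u_0)$.

It follows that the lifespan is contained in $I(u_0)$. The two are equal, because \eqref{eq:flow} is continuous on $I(u_0)$ with values in $H^2_+$. The map $(t,\zeta)\mapsto\Theta_t\zeta$ is continuous in each coordinate and preserves the $h^s$ norm, so it is continuous on $\R\times(\cP_k\cap h^s)$. With Theorem~\ref{thm:diffeo}, this proves (i).

For (ii), let $\zeta=\Phi(u_0)$. At a finite endpoint $T$ we have $\Theta_T\zeta\in\Sigma_k$. By Corollary~\ref{cor:bij}, $u(t)=\Psi(\Theta_t\zeta)$ converges weakly to $u_*=\Psi(\Theta_T\zeta)$, and
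\[
 \|u_0\|^2-\|u_*\|^2=d(\Theta_T\zeta)\ge1.
\]
So no sequence $u(t_j)$ with $t_j\to T$ converges strongly in $\Lp$. Since $H^r_+$ embeds compactly in $\Lp$ for $r>0$, we conclude that $\|u(t)\|_{H^r}\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ap}]
We argue as \cite{Ba26} does for $s=0$. Let $\zeta=\Phi(u_0)$. The torus $\{\xi:|\xi_n|=|\zeta_n|\text{ for all }n\}$ is compact in $h^s$. By Theorem~\ref{thm:A}, $\Phi^{-1}$ is defined and uniformly continuous on it. The curve $\Theta_t\zeta$ is a uniform limit of $h^s$-valued trigonometric polynomials. Hence it is almost periodic, and so is its image under $\Phi^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
The set in question is the intersection over $m\in\N$ of the open sets $\{u_0\in\cO\cap H^s_+:[-m,m]\subset I(u_0)\}$. The points of $\cP_k\cap\C^{N+1}$ whose orbit meets $\Sigma_k$ form the image of $\R\times(\Sigma_k\cap\C^{N+1})$ under the smooth map $(t,\zeta)\mapsto\Theta_{-t}\zeta$. By Proposition~\ref{prop:codim}, the source is a finite union of manifolds of dimension at most $2N+1$. So the image is Lebesgue null in $\C^{N+1}$, and \emph{almost every point of $\cP_k\cap\C^{N+1}$ gives a global solution}. As $N$ varies, such points are dense in $\cP_k\cap h^s$. We conclude by Theorem~\ref{thm:B}.
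\end{proof}

For Theorem~\ref{thm:growth} we need an open family of invariant tori that all meet the singular set. We build it by attaching a unitary part to a small two-gap potential that vanishes at a point.

\begin{lemma}[Tori meeting the singular set]\label{lem:tori}
Let $\sigma=-1$ and $\rho>0$. There is a nonempty open set $\mathcal W\subset\cP_1\cap\C^4$ that is a union of tori $\{|\zeta_n|=\text{const}\}$, each of which meets $\Sigma_1$. On $\mathcal W$ one has $1<-\sum\gamma_n<1+\rho$.
\end{lemma}

\begin{proof}
Work first in $\cP_0$. There $\Psi$ is analytic near $0$ as a map $\C^3\to H^1_+$, and $\dd\Psi(0)\zeta=\sum\zeta_nz^n$. So the function
\[
 a^{-1}\,\Psi(ar_0,\,ar_1e^{i\theta_1},\,ar_2e^{i\theta_2})\big|_{z=1}
\]
extends analytically to $a=0$, where it equals $r_0+r_1e^{i\theta_1}+r_2e^{i\theta_2}$. This vanishes at $r=(1,1,1)$, $\theta=(\frac{2\pi}3,\frac{4\pi}3)$, with invertible $\theta$-derivative. Apply the implicit function theorem, fix a small $a>0$, and use $\la_n=n-a^2\sum_{p\le n}r_p^2$ as parameters in place of $r$. We obtain a continuous family of potentials $u\in H^1_+$, indexed by their eigenvalues $(\la_0,\la_1,\la_2)$ in a closed ball of $\R^3$. They satisfy $\Phi(u)\in\C^3$, $u|_{z=1}=0$, $0<\|u\|^2<\rho$, and
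\begin{equation}\label{eq:strict}
 \la_0<0<\la_1<\mu_1<\la_2<\mu_2<\la_3.
\end{equation}

Put $v=-u/(1-z)$. By Lemma~\ref{lem:fg}, $v\in\spn(f_0,f_1)$. Since $\hat v(n)=\sum_{l>n}\hat u(l)$, Hardy's inequality shows that $v\in\Lp$ depends continuously on the parameters. On $\Lp\oplus\C x$, with $\|x\|=1$ and $c\in\R$, set
\[
 V=S\oplus1,\qquad Y=1,\qquad X=u+x,\qquad\tilde L=(L_u\oplus c)+vx^*+xv^*.
\]
This is a model of defect one. Indeed, the blocks of \eqref{eq:model} reduce to \eqref{eq:key}, to $v+u=Sv$, and to $c+1=c+1$.

The vectors $f_n$ with $n\ge2$ remain eigenvectors of $\tilde L$. On $\spn(x,f_0,f_1)$, the matrix of $\tilde L$ is $\operatorname{diag}(c,\la_0,\la_1)$ plus bounded off-diagonal entries in the first row and column. So, as $c\to-\infty$ and uniformly in the parameters, the eigenvalues of $\tilde L$ satisfy
\[
 (\tilde\la_0,\tilde\la_1,\tilde\la_2,\tilde\la_3)=(c,\la_0,\la_1,\la_2)+o(1),\qquad\tilde\la_{n+1}=\la_n\quad(n\ge2).
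\]
In particular $\tilde\gamma_n=0$ for $n\ge4$. By \eqref{eq:strict}, the chain \eqref{eq:ck} holds with $k=1$ once $-c$ is large. The coordinates of the model then lie in $\Sigma_1\cap\C^4$.

Let $(c,\la_0,\la_1,\la_2)$ range over a closed ball in $\R^4$ of fixed small radius $r_*$, centered at a very negative value of $c$. The continuous map sending this point to $(\tilde\la_0,\dots,\tilde\la_3)$ is within $r_*/2$ of the identity. By Brouwer's theorem, its image contains the concentric open ball of radius $r_*/2$. Let $\mathcal W$ be the set of $\zeta\in\cP_1\cap\C^4$ with $(\la_n(\zeta))_{n\le3}$ in that ball. These four eigenvalues determine the torus of $\zeta$, so each torus in $\mathcal W$ meets $\Sigma_1$. Finally, $-\sum\gamma_n=\|X\|^2=1+\|u\|^2$ by \eqref{eq:trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $\mathcal M=\Psi(\mathcal W\setminus\Sigma_1)$. By Theorem~\ref{thm:B} and Lemma~\ref{lem:fg}, it is a nonempty $8$-dimensional analytic manifold of smooth rational functions, with masses in $(1,1+\rho)$.

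The map $(\la_0,\la_1,\la_2)\mapsto(\omega_1,\omega_2,\omega_3)$ is an affine bijection. So the tori with rationally independent $\omega_1,\omega_2,\omega_3$ are dense in $\mathcal W$. Take such a torus and a point $\zeta_*\in\Sigma_1$ on it. By \eqref{eq:U}, $V$ is unchanged under $\zeta\mapsto e^{i\theta}\zeta$, so $e^{i\theta}\zeta_*\in\Sigma_1$ for all $\theta$. By Kronecker's theorem, the points $e^{i\theta}\Theta_{-t}\zeta_*$ with $t>0$ are dense in the torus. Those lying in the open set $\mathcal W\setminus\Sigma_1$ give solutions with finite forward lifespan. This proves (i).

For $m\ge1$, let $\mathcal G_m$ be the set of $u_0\in\mathcal M$ such that $[-m,m]\subset I(u_0)$ and
\[
 \|u(t)\|_{H^{1/m}}>m\chi(t)\qquad\text{for some }t\in I(u_0)\text{ with }t>m.
\]
It is open by Theorem~\ref{thm:C}(i). To see that it is dense, recall that the condition $[-m,m]\subset I(u_0)$ is open, and that it holds almost everywhere in $\mathcal M$ by the proof of Corollary~\ref{cor:generic}. By (i), the data that satisfy it and blow up at a finite time $T>m$ are dense. These data belong to $\mathcal G_m$ by Theorem~\ref{thm:C}(ii).

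By Baire's theorem, $\bigcap_m\mathcal G_m$ is a dense $G_\delta$ subset of $\mathcal M$. Its elements give global solutions with $\limsup_{t\to+\infty}\|u(t)\|_{H^s}/\chi(t)=\infty$ for every $s>0$. Finally, a rotation of a finite-dimensional torus is recurrent, so $\Theta_{t_j}\Phi(u_0)\to\Phi(u_0)$ in $\C^4$ along some sequence $t_j\to+\infty$. By Theorem~\ref{thm:diffeo}, $u(t_j)\to u_0$ in every $H^s_+$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba24} R.~Badreddine, \emph{On the global well-posedness of the Calogero--Sutherland derivative nonlinear Schr\"odinger equation}, Pure Appl. Anal. \textbf{6} (2024).

\bibitem{Ba25} R.~Badreddine, \emph{Traveling waves and finite gap potentials for the Calogero--Sutherland derivative nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire (2025).

\bibitem{Ba26} R.~Badreddine, \emph{Complete integrability of the Calogero--Sutherland DNLS equation on $L^2_+(\mathbb T)$}, arXiv:2609.23625.

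\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{CL} X.~Chen and E.~Lenzmann, \emph{Finite-time blow-up for the Calogero--Sutherland derivative NLS on $\mathbb T$}, arXiv:2605.28789.

\bibitem{GMR} S.~R.~Garcia, J.~Mashreghi and W.~T.~Ross, \emph{Introduction to model spaces and their operators}, Cambridge University Press, 2016.

\bibitem{GG} P.~G\'erard and S.~Grellier, \emph{The cubic Szeg\H o equation and Hankel operators}, Ast\'erisque \textbf{389} (2017).

\bibitem{GK} P.~G\'erard and T.~Kappeler, \emph{On the integrability of the Benjamin--Ono equation on the torus}, Comm. Pure Appl. Math. \textbf{74} (2021).

\bibitem{GKT} P.~G\'erard, T.~Kappeler and P.~Topalov, \emph{On the analyticity of the nonlinear Fourier transform of the Benjamin--Ono equation on $\mathbb T$}, arXiv preprint, 2021.

\bibitem{GL24} P.~G\'erard and E.~Lenzmann, \emph{The Calogero--Moser derivative nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. \textbf{77} (2024).

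\bibitem{GL26} P.~G\'erard and E.~Lenzmann, \emph{The half-wave maps equation on $\mathbb T$: Global well-posedness in $H^{1/2}$ and almost periodicity}, arXiv:2602.20895.

\bibitem{GS} V.~Guillemin and S.~Sternberg, \emph{The Gelfand--Cetlin system and quantization of the complex flag manifolds}, J. Funct. Anal. \textbf{52} (1983).

\bibitem{KP} T.~Kappeler and J.~P\"oschel, \emph{KdV \& KAM}, Springer, 2003.

\bibitem{Kato} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{KMV} R.~Killip, K.~Marsden and M.~Vi\c san, \emph{The Hamiltonian formulation of continuum Calogero--Moser models}, arXiv:2604.09479.

\bibitem{Simon} B.~Simon, \emph{Trace ideals and their applications}, 2nd ed., American Mathematical Society, 2005.

\bibitem{SNF} B.~Sz.-Nagy, C.~Foias, H.~Bercovici and L.~K\'erchy, \emph{Harmonic analysis of operators on Hilbert space}, 2nd ed., Springer, 2010.

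\end{thebibliography}

\end{document}
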